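# Far-Fetched Tours: The Worst Case of Farthest Insertion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farthest insertion builds a travelling salesman tour by repeatedly taking the point farthest from those already visited and inserting it where it costs least. Its approximation ratio has been known to be $O(\log n)$ since 1977, and it has remained open whether the ratio is bounded. We show that it is not: in general metric spaces it can be $\Omega(\log n/\log\log n)$, while the previous lower bound was $6.5$. We also prove that in Euclidean space of any dimension the ratio is $O(\log\log n)$. The upper bound uses a counting argument loosely inspired by graph burning, and the lower bound exploits the place where that proof needs Euclidean geometry.

## 1 Introduction

Insertion heuristics are among the oldest methods for the travelling salesman problem. Given $n$ points of a metric space and a starting point, such a heuristic grows a closed tour one point at a time. The *cost* of inserting a point $p$ into an edge $ab$ is
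$$d(a,p)+d(p,b)-d(a,b),$$
and each new point goes into an edge of least cost. The heuristics differ in the order of the points. *Farthest insertion* always takes a point whose distance to the nearest vertex of the current tour is largest. We write $T$ for the length of the resulting tour and $L$ for the length of an optimal one.

Rosenkrantz, Stearns and Lewis [10] proved that every order gives
$$T\le(\lceil\log_2 n\rceil+1)L,$$
and that the nearest and cheapest insertion rules have ratio at most $2$. Farthest insertion outperforms both rules in experiments [6, 10], which raises the following question.

**Question.** Is there a constant $C$ such that farthest insertion always satisfies $T\le CL$?

For other orders the answer is known. Azar [2] and Bafna, Kalyanasundaram and Pruhs [3] found orders with ratio $\Omega(\log n/\log\log n)$ in the plane, and Azar showed that a random order also has unbounded ratio. For farthest insertion, to the best of our knowledge, the strongest lower bounds are those of Hurkens [5] (see also [6]): $6.5$ in general and $2.43$ in the plane. The logarithmic upper bound had not been improved in either setting.

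We answer the question in the negative, and determine the ratio up to a factor $O(\log\log n)$.

**Theorem 1.** *For every large $n$, there are a metric space with at most $n$ points and a starting point from which every run of farthest insertion satisfies*
$$T=\Omega\left(\frac{\log n}{\log\log n}\right)L.$$

Our second result shows that Euclidean instances behave much better. In particular, the bad planar orders of [2, 3] cannot be farthest-first.

**Theorem 2.** *For any $n\ge3$ points in a Euclidean space, every run of farthest insertion satisfies*
$$T=O(\log\log n)\,L.$$
*The implied constant does not depend on the dimension.*

One step in the proof of Theorem 2 is loosely inspired by an idea of Bastide, Bonamy, Bonato, Charbit, Kamali, Pierron and Rabie [4] on graph burning. They cover a tree by balls centred on a long path. If the tree does not behave like that path at some radius, then there is a witness lying off the path. Different radii have different witnesses, so the size of the tree pays for all the failures together. Norin and Turcotte [8] later studied the same covering problem for metric trees.

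We make an analogous count on a Steiner tree of the points, at the radii through which farthest insertion passes. Our witnesses are side branches, detours and shortcuts. The resulting estimate, Lemma 5, is a square-sum bound of the kind introduced by Jones [7] and extended by Okikiolu [9] and Schul [11]. We prove the version we need directly.

Where the points look like a line, Euclidean geometry makes it cheap to insert a point next to an end of any edge passing over it. This fails in general metrics, and Theorem 1 comes from making it fail at every scale, on points of a line. As in [1, 2, 3], the construction lets the optimum grow slowly over many scales. Its new feature is that the tour runs along the line many times and all of these passes grow together.

We close the introduction with some standard facts. Let $p_1,\dots,p_n$ be the points in order of insertion, and let $c_t$ be the distance from $p_t$ to $\{p_1,\dots,p_{t-1}\}$. Then $c_2\ge c_3\ge\cdots$. The points $p_1,\dots,p_t$ are pairwise at distance at least $c_t$, so $c_t\le L/t$. Inserting $p_t$ beside its nearest vertex costs at most $2c_t$. Hence
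$$\operatorname{cost}(p_t)\le 2c_t\qquad\text{and}\qquad T\le 2L\ln n.\tag{1}$$

Section 2 proves Theorem 1, Section 3 proves Theorem 2, and Section 4 lists what remains open. All implied constants are absolute.

## 2 General metrics

### 2.1 A line with discounts

Fix an odd integer $m\ge3$, and put $\varepsilon=1/(2m)$ and $k=\lceil3m\ln m\rceil$. For every integer $i\le k$, negative ones included, let
$$\ell_i=m2^i,\qquad u_i=(1+\varepsilon)^{k-i}.$$
A *coin of index $i$* has value $\ell_i$ and price $u_i\ell_i$. Larger coins have a higher price, but a lower price per unit of value. For $t\ge0$, let $f(t)$ be the infimum of the prices of finite collections of coins of total value at least $t$.

The function $f$ is nondecreasing and subadditive, and $f(t)\ge t$. Thus $f(|x-y|)$ is a metric on the line. Any collection either contains a coin of index at least $i$, or pays at least $u_i$ per unit. Therefore
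$$f(t)\ge u_it\quad(0\le t\le\ell_i),\qquad f(\ell_i)=u_i\ell_i,\qquad f(q\ell_k)=q\ell_k\quad(q\in\mathbb N).$$

For $i<k$, inserting the midpoint of an edge of span $\ell_{i+1}$ costs
$$\delta_i=2f(\ell_i)-f(\ell_{i+1})=2\varepsilon u_{i+1}\ell_i.$$
This quantity increases with $i$, and
$$\delta_i\le2\varepsilon u_i\ell_i=u_i2^i\le f(2^i).\tag{2}$$
The construction rests on the fact that no competing edge is cheaper.

**Lemma 3.** *Let $0\le i<k$ and $i\le j\le k$, and let $a$ be a multiple of $2^i$ with $0<a<\ell_j$. Then*
$$f(a)+f(\ell_j-a)-f(\ell_j)\ge\delta_i.$$

We deduce the theorem before proving the lemma.

### 2.2 Proof of Theorem 1

Let $W$ be the power of two with $3\ell_k\le W<6\ell_k$, and let $D=6\ell_k$, so that $f(W)\le D$. For $0\le i\le k$, put
$$I_i=[\ell_k-\ell_i,\ 2\ell_k+\ell_i].$$
The *line points* of level $k$ are the multiples of $2^k$ in $[0,W]$. Those of level $i$, for $0\le i<k$, are the odd multiples of $2^i$ in $I_i$. The intervals $I_i$ increase with $i$, so every multiple of $2^i$ in $I_i$ is a line point of level at least $i$.

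Divide the line points into $m$ *classes* according to their residue modulo $m$. As $m$ is odd, the points of level $k$ in class $j$ form an arithmetic progression of difference $\ell_k$. Call its first and last terms $a_j$ and $b_j$.

We add a starting point $o$, points $w_1,\dots,w_{m+1}$, and *ports* $y_1,z_1,\dots,y_m,z_m$. Let $d$ be the shortest-path metric of the following graph.

| Edge | Length |
|---|---|
| two line points $x,x'$ | $f(\lvert x-x'\rvert)$ |
| $o$ and any line point | $D$ |
| $y_ja_j$, $\ z_jb_j$, $\ w_jy_j$, $\ w_{j+1}z_j$ | $D$ |
| $ow_j$ | $2D$ |
| any other pair made of a $w_j$ and a port | $3D$ |
| $w_iw_j$ | $4D$ |

Each listed edge is a shortest path between its ends. Distinct ports are at distance at least $2D$, each port is at distance $2D$ from $o$, and each $w_j$ is at distance at least $2D$ from every line point. The diameter is $4D$. Finally, for a line point $x$,
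$$d(y_j,x)=D+f(|x-a_j|),\quad d(z_j,x)=D+f(|x-b_j|),\quad d(y_j,z_j)=2D+b_j-a_j.$$

**Claim 4.** *Some run of farthest insertion from $o$ ends with a tour that, for every $j$, visits the points of class $j$ consecutively and in increasing order.*

*Proof.* The run has four stages.

*Stage 1.* Insert $w_1,\dots,w_{m+1}$. Each is at distance $2D$ from the current vertices, and no point is farther than that from $o$. From $w_2$ on, every edge has cost $4D$. We may therefore obtain the tour $o,w_1,\dots,w_{m+1}$.

*Stage 2.* Until the first line point is inserted, every remaining point is at distance exactly $D$ from the current vertices. Insert each $y_j$ into $w_jw_{j+1}$, at cost $0$. Then insert each $z_j$ into $y_jw_{j+1}$, at cost $b_j-a_j\le D$. No other edge is cheaper for $z_j$:

- an edge at $o$ costs at least $2D+D-2D$;
- an edge $w_iy_i$ or $z_iw_{i+1}$ costs at least $2D+D-D$;
- an edge $y_iw_{i+1}$ with $i\ne j$ costs at least $2D+3D-3D$;
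- an edge $y_iz_i$ costs at least $4D-3D$.

The tour now contains all $m$ edges $y_jz_j$.

*Stage 3.* Insert the points of level $k$: first $0$, then $W$, then the others by successive bisection. As $f$ is nondecreasing, this is a farthest-first order. The walk from $y_j$ through the level-$k$ points of class $j$, in increasing order, to $z_j$ is a shortest path. Each point can thus be inserted in its place at cost $0$.

*Stage 4.* For $i=k-1,\dots,0$, insert the points of level $i$ in any order. Let $p$ be the next one. All remaining points lie in $I_i$, so on the line they are within $2^i$ of a point of higher level. The distance from $p$ to the nearest current line point is exactly $2^i$. Hence $p$ is a farthest point.

The numbers $p\pm\ell_i$ are multiples of $2^{i+1}$ in $I_{i+1}$, so they are already in the tour. They are consecutive among the current points of the class of $p$, and we insert $p$ between them at cost $\delta_i$. This keeps each class in order. It also keeps the property that every edge between line points has span $\ell_j$ for some $i\le j\le k$.

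It remains to compare with the other edges.

- An edge between line points whose span contains $p$ costs at least $\delta_i$, by Lemma 3.
- Any other edge between line points costs at least $f(2^i)$, since $f$ is nondecreasing.
- An edge $y_ja_j$ or $b_jz_j$ costs at least $2f(2^i)$.
- Every remaining edge costs at least $D\ge f(2^i)$.

By (2), our choice is a cheapest one. ∎

All integers in $[\ell_k,2\ell_k]$ are line points. The final tour therefore contains at least $\ell_k-m+1\ge\ell_k/2$ edges of the form $\{x,x+m\}$, each of length $f(\ell_0)=u_0m$. So
$$T\ge u_0m\ell_k/2.$$

To bound $L$, visit the line points in increasing order and then the $3m+2$ other points. This gives $L\le Wf(1)+4D(3m+3)$. The coin of index $-\lfloor\log_2m\rfloor$ has value in $[1,2)$ and price at most $2u_0$ per unit, so $f(1)\le4u_0$. Moreover $u_0\ge e^{k/(3m)}\ge m$. Hence $L=O(u_0\ell_k)$ and $T/L=\Omega(m)$. The space has $2^{O(m\log m)}$ points, so $m$ may be taken of order $\log n/\log\log n$.

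Finally we remove the ties. Let $p_1,\dots,p_N$ be the run of Claim 4, and let $C=4^{N+1}$. For $s<t$, put $\omega_{ts}=2$ if $p_s$ is an end of the edge into which $p_t$ was inserted, and $\omega_{ts}=1$ otherwise. For $\eta>0$, define
$$d'(p_t,p_s)=d(p_t,p_s)+\eta\,(C-\omega_{ts}4^t).$$
The added terms lie in $[\eta C/2,\eta C]$, so $d'$ is a metric.

At step $t$, the distance from $p_t$ to the current vertices rises by at least $\eta(C-2\cdot4^t)$, while that of any later point rises by at most $\eta(C-4^{t+1})$. For $t\ge4$, the cost of the chosen edge rises by at most $\eta(C-3.5\cdot4^t)$, and that of any other edge by at least $\eta(C-3\cdot4^t)$. The run is therefore forced under $d'$. Taking $\eta$ small proves the theorem. ∎

### 2.3 Proof of Lemma 3

Put $b=\ell_j-a$, and take two collections of coins of values at least $a$ and $b$. We must show that their total price is at least $f(\ell_j)+\delta_i$.

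If one collection contains a coin of index at least $j$, the total price is at least $f(\ell_j)+f(2^i)$, and (2) applies. Assume then that all indices are less than $j$. If $j>i$, the total price is at least
$$u_{j-1}\ell_j=f(\ell_j)+\delta_{j-1}\ge f(\ell_j)+\delta_i.$$

Now let $j=i$. Let $V$ be the total value of both collections, and let $V_t$ be the total value of their coins of index at least $i-t$. Let $\tau$ be least with $V_\tau\ge\ell_i$.

For $0\le t<\tau$, the number $V_t$ is a multiple of $\ell_{i-t}$ smaller than $\ell_i$. Hence $V-V_t\ge\ell_{i-t}$. A coin of index $i-s$ costs at least $u_i(1+s\varepsilon)$ per unit, so the total price is at least
$$u_iV+\varepsilon u_i\sum_{t<\tau}(V-V_t)\ \ge\ u_iV+2\varepsilon u_i(\ell_i-\ell_{i-\tau})\ =\ u_i(V-2^{i-\tau})+2\varepsilon u_i\ell_i.$$

Let $\alpha$ and $\beta$ be the contributions of the two collections to $V_\tau$. Since $\alpha+\beta\ge a+b$, we may assume by symmetry that $\alpha\ge a$. Here $\alpha$ is a multiple of $m2^{i-\tau}$, and $a=q2^i$ with $0<q<m$. As $m$ is odd, $\alpha-a$ is a nonzero multiple of $2^{i-\tau}$. Thus
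$$V\ge\alpha+b\ge\ell_i+2^{i-\tau}.$$
The total price is at least $u_i\ell_i+2\varepsilon u_i\ell_i\ge f(\ell_i)+\delta_i$. ∎

## 3 Euclidean spaces

### 3.1 Two lemmas

For $r>0$, let
$$N(r)=\{p_1\}\cup\{p_t:c_t>r\}.$$
This is an initial segment of the insertion order. Its points are more than $r$ apart, and every input point is within $r$ of it. If $|N(r)|\ge2$, then $|N(r)|\le L/r$. Let $S(r)\le L$ be the length of a shortest Steiner tree of $N(r)$. The function $S$ is nonincreasing.

Given $\rho\ge r$ and $x\in N(r)$, consider the lines joining $x$ to the other points of $N(r)$ within distance $\rho$. Let $\theta(x)\in[0,\pi/2]$ be the largest angle between two of these lines, or $0$ if there are none.

**Lemma 5.** *For $0<r\le\rho\le R$,*
$$\sum_{x\in N(r)}\theta(x)^2=O\left(\frac{S(r)-S(R)}{r}+\frac{L\rho}{Rr}\right).$$

Put $\lambda=\ln n$. By (1), we may assume $\lambda\ge100$. *Phase $r$* consists of the insertions of the points $p_t$ with $t\ge4$ and $r<c_t\le1.1r$. Define
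$$E(r)=1+\frac{S(r)-S(\lambda^3r)}{r}+\frac{L}{\lambda r}.$$

**Lemma 6.** *Let $A$ and $A'$ be the numbers of vertices at which the tour has an acute angle before and after phase $r$. The phase costs $O(r(A+E(r)))$, and $A'\le A+O(E(r))$.*

The theorem follows quickly from Lemma 6, whose proof uses Lemma 5.

*Proof of Theorem 2.* Let $r_i=1.1^{-i}L$, and consider the phases $r_1,\dots,r_I$ with $I=\lceil\log_{1.1}n\rceil$. The tour on the first three points has length at most $L$. By (1), the insertions after phase $r_I$ cost at most $2L$ in total.

Before phase $r_i$, there are at most $3+O(\sum_{j<i}E(r_j))$ acute angles. As the $r_i$ decrease geometrically,
$$T=O\Big(L+\sum_{i=1}^Ir_iE(r_i)\Big)=O\Big(L+\sum_{i=1}^I\big(S(r_i)-S(\lambda^3r_i)\big)\Big).$$
Let $h=\lceil\log_{1.1}\lambda^3\rceil$. Then $S(\lambda^3r_i)\ge S(r_{i-h})$, so the last sum telescopes to at most $hL=O(L\log\log n)$. ∎

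### 3.2 Proof of Lemma 5

We use the Hardy–Littlewood maximal theorem [12, Chapter I]. For a finite measure $\mu$ on $\mathbb R$, let $M\mu(t)$ be the supremum of $\mu(J)/|J|$ over the intervals $J$ containing $t$. Then $|\{M\mu>u\}|=O(\|\mu\|/u)$ for $u>0$. For a density $g\in L^2$, we have $\int(Mg)^2=O(\int g^2)$.

Put $\Delta=S(r)-S(R)$. If $|N(R)|=1$, then $\Delta=S(r)$. The lemma follows in this case because $|N(r)|\le2S(r)/r$ whenever $|N(r)|\ge2$. So assume $|N(R)|\ge2$.

Let $\Gamma$ be a shortest Steiner tree of $N(r)$, and let the *spine* be its minimal subtree containing $N(R)$. All witnesses are counted through one observation:

> (∗) No modification of $\Gamma$ that keeps $N(R)$ connected saves more than $\Delta$ in length.

In particular, the part of $\Gamma$ off the spine has length at most $\Delta$. Cut the spine at its branch points and at the points of $N(R)$. This gives at most $2|N(R)|\le2L/R$ paths, which we call *arcs*. The *foot* $x^*$ of $x\in N(r)$ is the point at which the path in $\Gamma$ from $x$ reaches the spine.

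We first discard three sets of points. Since $\theta\le\pi/2$, it is enough to bound their sizes.

**Side branches.** Discard $x$ if the path from $x$ to $x^*$ is longer than $r/4$. The initial pieces of length $r/4$ of these paths are disjoint and lie off the spine, so at most $4\Delta/r$ points are discarded. The feet of the remaining points are more than $r/2$ apart.

**Ends of arcs.** Discard $x$ if $x^*$ is within $5\rho$, along an arc, of an end of that arc. This removes $O(L\rho/(Rr))$ points.

**Shortcuts.** Discard $x$ if some $y\in N(r)$ with $|x-y|\le\rho$ has its foot outside the interior of the arc containing $x^*$. We show that this removes $O(\Delta/r)$ points.

Cut the arcs into pieces of length $\rho$, allowing one shorter piece per arc. Each piece contains $O(\rho/r)$ feet of such points $x$. From every piece containing one, choose one such $x$ and a corresponding $y_x$. Let $K$ be the number of chosen points, and let $W_x$ be the open subpath of length $10\rho$ centred at $x^*$.

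Say that distinct chosen points $x,x'$ *conflict* if $W_x$ meets $W_{x'}$, or $y_x^*\in W_{x'}$, or $y_{x'}^*\in W_x$. Each $W_x$ meets $O(1)$ others, and each point of the spine lies in $O(1)$ of them. There are thus $O(K)$ conflicting pairs, and we can select $\Omega(K)$ points with no conflict.

Delete from $\Gamma$ all side branches attached inside the selected paths $W_x$. This deletes no point of $N(R)$ and no selected $y_x$. For each selected $x$ in turn, add the segment $x^*y_x$, which has length at most $2\rho$. The cycle it creates contains one entire half of $W_x$, and we delete that half. Each step keeps $N(R)$ connected, leaves the other selected paths and points intact, and saves at least $3\rho$. By (∗), $K=O(\Delta/\rho)$, as required.

**Detours.** It remains to bound $\theta$ on the surviving points. Parametrize an arc by length as $\gamma:[0,\ell]\to\Gamma$. Let $e$ be a unit vector in the direction of its chord, and let $g=|\gamma'-e|$ on $[0,\ell]$ and $g=0$ elsewhere. Then
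$$\int g^2=2\big(\ell-|\gamma(\ell)-\gamma(0)|\big).$$
Replacing all arcs by their chords and applying (∗), we see that these integrals sum to at most $2\Delta$.

Let $\mu$ be the measure that puts at each $t\in(0,\ell)$ the total length of the side branches attached at $\gamma(t)$. Over all arcs, these measures have total mass at most $\Delta$.

Take a surviving point $x$ with $x^*=\gamma(s)$. Put $J_x=[s-r/4,s+r/4]$ and
$$\beta(x)=\sup_{J\supseteq J_x}\frac1{|J|}\Big(\int_Jg+\mu(J)\Big),$$
where $J$ ranges over closed intervals. Any other $y\in N(r)$ within $\rho$ of $x$ has a foot $\gamma(t)$ with $0<t<\ell$. Following the path in $\Gamma$ from $x$ to $y$ gives
$$y-x=(t-s)e+v,\qquad |v|\le\beta(x)\,(|t-s|+r/2).$$
Now $|t-s|\le|y-x|+|v|$ and $r<|y-x|$. So if $\beta(x)\le1/2$, then $|v|\le3\beta(x)|y-x|$. In all cases it follows that $\theta(x)\le10\min\{\beta(x),1\}$.

The intervals $J_x$ are disjoint, and $\beta(x)\le Mg+M\mu$ throughout $J_x$. Summing over the surviving points with feet on this arc, we get
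$$r\sum_x\theta(x)^2=O\Big(\int(Mg)^2+\int\min\{M\mu,1\}^2\Big)=O\Big(\int g^2+\|\mu\|\Big).$$
The sum over all arcs is $O(\Delta)$. ∎

### 3.3 Proof of Lemma 6

We may assume that the phase is nonempty. All vertices below belong to $N(r)$, so they are more than $r$ apart, and every insertion costs at most $2.2r$. A vertex is *old* if it is in the tour when the phase begins.

Write $E=E(r)$, and apply Lemma 5 with $\rho=\lambda^2r\ge10^4r$ and $R=\lambda^3r$. This gives $\sum\theta(x)^2=O(E)$.

**Regular vertices.** Call $x$ *regular* if $\theta(x)\le0.01$. There are $O(E)$ irregular vertices. Two vertices within $\rho$ of a regular $x$ subtend at $x$ an angle of at most $0.01$ or at least $\pi-0.01$. We say accordingly that they lie on the *same side* or on *opposite sides* of $x$. A ball of radius $10r$ contains $O(1)$ regular vertices, since they are $r$-separated and lie in a narrow double cone around any one of them.

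We need three facts about a regular vertex $p$ and vertices $a,b$ within $\rho$ of it.

**(F1)** *If $a$ and $b$ are on opposite sides of $p$, inserting $p$ into $ab$ costs at most $|p-a|\,\theta(p)^2/2$.*

Indeed, projecting on the line $pb$ gives $|a-b|\ge|p-b|+|p-a|\cos\theta(p)$.

**(F2)** *If $a$ and $b$ are on the same side of $p$ and $|p-b|\le|p-a|$, then $|a-b|\le|p-a|-0.99|p-b|$. Inserting $p$ into $ab$ therefore costs at least $1.99|p-b|$.*

Indeed, $b$ is within $0.01|p-b|$ of the point of the segment $pa$ at distance $|p-b|$ from $p$.

**(F3)** *Suppose that $a$ is regular, $|p-a|\le1.5r$, and $b$ is within $\rho$ of $a$ and on the same side of $a$ as $p$. Then inserting $p$ into $ab$ costs at most $r\theta(p)^2$.*

Indeed, $|a-b|\le|a-p|$ would give $|p-b|<r$, by (F2) applied at $a$. So $|a-b|>|a-p|$. In the triangle $apb$, the angle at $a$ is at most $0.01$ and the angle at $p$ exceeds the angle at $b$. Hence $a$ and $b$ are on opposite sides of $p$, and (F1) applies.

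**Long and short edges.** Consider the tour at the end of the phase as a closed curve. Place marks in the interiors of its edges so that every subpath without a mark has length at most $\rho/1000$. By (1), $O(1+\lambda L/\rho)=O(E)$ marks suffice.

Each edge present during the phase corresponds to a subpath of this curve and carries the marks of that subpath. An insertion is *separating* if both new edges carry marks. There are $O(E)$ separating insertions.

A *lineage* is the sequence of edges that carry a given nonempty set of marks. There are $O(E)$ lineages. Each of the two *ends* of a lineage moves through a set of vertices, its *track*, which has diameter at most $\rho/1000$.

A lineage and its edges are *long* if its first edge has length at least $\rho/2$. All other edges, including the unmarked ones, are *short*. Short edges have length at most $0.51\rho$. A nonseparating insertion of $p$ into a short edge creates two short edges. If the edge is long, it moves one end from a vertex $a$ to $p$ and creates an unmarked edge $ap$. We call this a *step* of that end.

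Fix an end of a long lineage. Let $u$ be the unit vector along the first edge of the lineage, pointing away from this end. Choose a line joining a regular vertex of the track to another vertex within $\rho$, and let $e$ be a unit vector along it. If there is no such line, choose $e$ arbitrarily. Orient $e$ so that
$$\kappa=\langle e,u\rangle\ge0.$$
Every line joining a regular vertex of the track to a vertex within $\rho$ makes an angle of at most $0.02$ with $e$. We call the direction $e$ *forward* and $-e$ *backward*. The end is *steep* if $\kappa\le0.2$.

Suppose that the end is at $a$, that $|p-a|\le\rho/1000$, and that $a$ or $p$ is a regular vertex of the track. From every point of the segment $ap$, the direction towards the other end is within $0.01$ of $u$. The cost of inserting $p$ into the long edge is therefore
$$\begin{cases}(1-\kappa\pm0.03)\,|p-a|&\text{if $p$ is forward of $a$},\\ (1+\kappa\pm0.03)\,|p-a|&\text{if $p$ is backward of $a$}.\end{cases}\tag{3}$$

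**The potential.** A regular vertex with at least one short edge is *sharp* if its two edges lie on the same side of it. Here a long edge is deemed to lie on the forward side. A regular vertex with two short edges is sharp exactly when its angle is acute.

A steep end located at $a$ is *unsafe* if the other edge $aa'$ at $a$ has length at most $1.5r$ and $a'$ is sharp. Put
$$\Psi=\#\{\text{sharp vertices}\}+2\,\#\{\text{unsafe ends}\}.$$

The insertion of $p$ is *exceptional* if it is separating, or it is one of the first two steps of an end, or $p$ is within $10r$ of an irregular vertex (possibly itself). There are $O(E)$ exceptional insertions, and each changes $\Psi$ by $O(1)$.

**Claim 7.** *A nonexceptional insertion does not increase $\Psi$. It does not make an existing vertex with two short edges sharp.*

*Proof.* Let $p$ be the new vertex and $\delta\le2.2r$ its cost. All vertices within $10r$ of $p$ are regular. We distinguish four cases. In the last two, the end has already made two steps, so the two edges preceding it on the tour are unmarked and hence short.

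*Case 1: $p$ enters a short edge $ab$, and $a,b$ are on opposite sides of $p$.* Then $p$ is not sharp. The edges at $a$ and $b$ turn by at most $0.01$ and stay on their sides. No sharpness changes, and no end becomes unsafe.

*Case 2: $p$ enters a short edge $ab$, and $a,b$ are on the same side of $p$.* Say $|p-b|\le|p-a|$. By (F2), we have $\delta\ge1.99|p-b|$, so $|p-b|<1.11r$. Also $|p-a|>1.9r$, and $pa$ is the longest side of the triangle $abp$. Thus $a$ and $p$ are on opposite sides of $b$, and the edge at $a$ stays on its side.

The other edge at $b$ cannot lie on the side of $p$. If it did, it would cost less than $\delta$, by (F3) if it is short and by (3) if it is long. So $b$ was sharp and ceases to be, while $p$ is sharp.

The only ends that could become unsafe are at $a$ or $b$. An end at $a$ is safe because $|p-a|>1.5r$. There is no steep end at $b$, since by (3) its edge would cost at most $1.23|p-b|<\delta$.

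*Case 3: a forward step from $a$ to $p$.* Then $p$ is not sharp and no sharpness changes. Only the end that moved could become unsafe. In that event $a$ is sharp and $|p-a|\le1.5r$. The other edge at $a$ then lies on the side of $p$, and (F3) gives $\delta\le10^{-4}r$. But the end is steep, so (3) gives $\delta\ge0.77r$, a contradiction.

*Case 4: a backward step from $a$ to $p$.* By (3), we have $\delta\ge0.97|p-a|$, so $|p-a|<2.27r$. The vertex $p$ is sharp. If $a$ was sharp, it ceases to be, the end is now safe, and $\Psi$ does not increase.

Suppose that $a$ was not sharp. Its other edge $aa'$ then lies on the side of $p$. By (F1), $a$ and $a'$ cannot be on opposite sides of $p$. The triangle $aa'p$ therefore has angles at most $0.01$ at both $a$ and $p$. This gives
$$|p-a|>1.99r,\qquad|a-a'|<1.3r,\qquad|p-a'|<1.3r.$$
By (3), $(0.97+\kappa)\cdot1.99r\le2.2r$, so the end is steep.

The vertices $a$ and $p$ are on opposite sides of $a'$. The second edge at $a'$ is short, and by (F3) it cannot lie on the side of $p$. Hence $a'$ is sharp, and the end was unsafe.

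After the step this end is safe, because $|p-a|>1.5r$. There are two new sharp vertices, $a$ and $p$. They make no other end unsafe, since $a'$ has no long edge. So $\Psi$ does not increase. ∎

At any time, $O(E)$ vertices are irregular or incident with a long edge. Hence $\Psi\le A+O(E)$ at the start of the phase, and $A'\le\Psi+O(E)$ at its end. Claim 7 now gives $A'\le A+O(E)$.

It remains to bound the cost. Call an old vertex *calm* if it is regular and, throughout the phase, has two short edges and is not sharp. An old vertex that ever has a long edge is an endpoint of the first edge of a long lineage. By Claim 7, any other regular old vertex that is not calm is either sharp at the start or made sharp by an exceptional insertion. So only $A+O(E)$ old vertices are not calm.

Every new vertex $p$ is within $1.1r$ of an old vertex $q$. If $p$ is regular and $q$ is calm, then $q$ has a short edge on the side of $p$, and $p$ costs at most $r\theta(p)^2$ by (F3). These costs sum to $O(rE)$. There are $O(A+E)$ other new vertices, and each costs at most $2.2r$. This proves Lemma 6. ∎

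## 4 Conclusion and Further Directions

We have shown that farthest insertion has no constant approximation guarantee, and that its Euclidean worst case is exponentially smaller than its metric worst case.

The two proofs meet at (F3). In Euclidean space, a point lying under an edge and near one of its ends can be inserted at a cost governed by an angle, and the witnesses pay for all the angles. In the metric of Section 2, each edge has a discount on its whole length, and any point inserted into it pays that discount. This lets $m$ passes over one line keep pace with each other for about $m\log m$ scales.

Two gaps remain. In general metrics, we do not know whether the ratio is of order $\log n/\log\log n$, of order $\log n$, or in between. The extra logarithm in our construction comes from the scales needed for the line to outgrow the $m$ initial edges.

In Euclidean space, we do not know whether the ratio is bounded, even in the plane. The factor $\log\log n$ enters only in the final summation, where each witness is used by $O(\log\log n)$ consecutive phases. It would be interesting to decide whether a point set can really force this reuse.
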